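\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Triality maps and Hurwitz's problem]{Triality maps and a superlinear
lower bound in Hurwitz's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

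\begin{abstract}
If $(x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)$ is a sum of $N$ squares of real
bilinear forms, then $N\geq c(rs)^{17/28}$ for an absolute constant $c>0$. For
$r=s=n$ this gives $N\geq cn^{17/14}$. The lower bounds known before were linear
in $n$ for real coefficients, and of order $n^{6/5}$ for integer coefficients.

The proof studies a linear map between orthogonal Lie algebras attached to any
such identity. For an eight-dimensional symmetric composition algebra, this map
is one half of the triality automorphism of order $3$. As a consequence, a
finitely generated composition algebra with positive definite norm either is
finite dimensional or grows faster than any polynomial.
\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

The theory of composition algebras starts with Hurwitz's theorem \cite{Hur98},
which confines them, in finite dimension, to the dimensions $1$, $2$, $4$ and
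$8$. Inside these dimensions the picture is very precise. Symmetric composition
algebras of dimension $8$ are governed by automorphisms of order $3$ (see
\cite[Chapter VIII]{KMRT}), and the order $3$ elements in $G_2$, together with
the corresponding idempotents, were classified over all fields in \cite{Eld18}.

Much less is known about the question that Hurwitz left open in the same paper:
for which $r$, $s$ and $N$ is there an identity
\begin{equation}\label{eq:Hurwitz}
(x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=z_1^2+\cdots+z_N^2,
\end{equation}
with each $z_k$ bilinear in $x$ and $y$? The monograph \cite{Sha00} gives an
account of this problem. Denote by $N_\FF(n)$ the least possible $N$ for $r=s=n$
and coefficients in $\FF$. Trivially $n\leq N_\FF(n)\leq n^2$, and the
Hurwitz--Radon formulas give $N_\ZZ(n)=O(n^2/\log n)$.

Since the work of Stiefel and Hopf \cite{Hop41}, lower bounds over $\RR$ have
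come from topology, and they give $N_\RR(n)\geq(2-o(1))n$ (see
\cite{Jam63,HWY11}). The argument for this uses only that the bilinear map has no
zero divisors. It cannot go beyond $2n-1$, because multiplication of polynomials
has no zero divisors either. For integer coefficients the problem becomes
combinatorial, and Hrube\v{s}, Wigderson and Yehudayoff \cite{HWY13} proved that
$N_\ZZ(n)\geq cn^{6/5}$. This is the closest earlier result. The same authors
\cite{HWY11} showed that a bound $n^{1+\varepsilon}$ over the complex numbers
would imply an exponential lower bound for noncommutative circuits computing the
permanent. In the other direction, Hrube\v{s} \cite{Hru24} found complex
identities with $N=O(n^{1.62})$. As far as I know, it has remained open whether
$N_\RR(n)/n$ is bounded.

The aim here is to prove that it is not: $N_\RR(n)\geq cn^{17/14}$ (Theorem
\ref{th:main}). The exponent is larger than $6/5$, so the bound is new for
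integer coefficients too. The order of magnitude of $N_\RR(n)$ is not determined,
and nothing is proved over the complex numbers, since positivity is used at every
step.

The starting point is that the triality automorphism of a symmetric composition
algebra has a counterpart for any real identity \eqref{eq:Hurwitz}. This is a
linear map $L:\so_r\rightarrow\so_s$, no longer a homomorphism, which is subject
to one positivity condition. If $N$ is small, then $L$ has many large singular
values. On the other hand, a tensor product of \emph{three} skew-symmetric
operators is skew-symmetric, so its quadratic form is zero. Together with
positivity, this limits the number of large singular values.

Section \ref{se:compositions} defines the map $L$ and relates it to triality.
Section \ref{se:squares} collects some elementary estimates. In Section
\ref{se:moments} it is shown that the fourth powers of the singular values of $L$
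have a large sum if $N$ is small. Section \ref{se:three} contains the main
inequality (Theorem \ref{th:three}), which involves three copies of a
composition. To apply it, $L$ has to be evenly spread, and this is arranged in
Section \ref{se:balanced}. Finally, Section \ref{se:Hurwitz} proves the lower
bound and derives a growth theorem for composition algebras. The classification
results quoted above are not needed in the proofs.

\smallskip

Up to Theorem \ref{th:main}, all vector spaces are finite dimensional and
Euclidean. On $\End(X)$ we use the normalized trace $\tau=\tr/\dim X$ and the
scalar product $\la a,b\ra=\tau(a^tb)$, with norm $|a|$. The subspace of
skew-symmetric operators is $\so(X)$. A sum over $\alpha$, $\alpha'$, $\beta$ or
$\beta'$ runs over an orthonormal basis of the relevant space $\so(X)$.

For a linear map $L$ between Euclidean spaces, $L^*$ is its adjoint, $\|L\|$ its
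operator norm, and $\|L\|_p^p$ the sum of the $p$-th powers of its singular
values. H\"older's inequality for these norms will be used freely. The notation
$A\ll B$ means that $A\leq CB$ for an absolute constant $C$.

\section{Compositions and triality maps}\label{se:compositions}

\begin{df}
A \emph{composition of size $[r,s,N]$} is a bilinear map
$f:X\times Y\rightarrow Z$, where $X$, $Y$, $Z$ have dimensions $r,s,N\geq 1$,
such that $|f(x,y)|=|x|\,|y|$ for all $x\in X$ and $y\in Y$.
\end{df}

In orthonormal bases, this is the same thing as a real identity
\eqref{eq:Hurwitz}. Note that $N\geq\max\{r,s\}$.

To any linear map $L:\so(X)\rightarrow\so(Y)$ we attach the symmetric operator
\[
[L]=\sum_\alpha\alpha\otimes L(\alpha)\in\End(X\otimes Y).
\]
It does not depend on the orthonormal basis, and $L\mapsto[L]$ is a bijection
onto $\so(X)\otimes\so(Y)$. For any two such maps,
\begin{equation}\label{eq:traces}
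\tau([L])=0,\qquad \tau([L][M])=\tr(L^*M).
\end{equation}
A \emph{singular value decomposition} of $L$ is an expression
\begin{equation}\label{eq:svd}
[L]=\sum_j c_j\,\alpha_j\otimes\beta_j,
\end{equation}
with $c_j>0$ and orthonormal families $(\alpha_j)$ in $\so(X)$ and $(\beta_j)$ in
$\so(Y)$.

\begin{df}
The map $L$ is \emph{admissible} if $\id+[L]$ is positive semidefinite.
\end{df}

\begin{proposition}\label{pr:triality_map}
Let $f$ be a composition of size $[r,s,N]$, and define $G_f\in\End(X\otimes Y)$
by
\[
\la G_f(x\otimes y),x'\otimes y'\ra=\la f(x,y),f(x',y')\ra.
\]
Then $G_f$ has rank at most $N$, and $G_f=\id+[L_f]$ for a unique admissible map
$L_f$.
\end{proposition}
\begin{proof}
The operator $G_f$ is a Gram matrix of vectors of $Z$, so it is positive
semidefinite of rank at most $N$. Linearizing the composition law in $x$ gives
$\la f(x,y),f(x',y)\ra=\la x,x'\ra|y|^2$. Thus the multilinear form
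$\la f(x,y),f(x',y')\ra-\la x,x'\ra\la y,y'\ra$ is alternating in $y,y'$. By
symmetry it is alternating in $x,x'$. Hence $G_f-\id\in\so(X)\otimes\so(Y)$.
\end{proof}

We call $L_f$ the \emph{triality map} of $f$, because of the following example.

\begin{example}\label{ex:symmetric}
Let $(\cS,*)$ be a real symmetric composition algebra of dimension $8$ with
positive definite norm, and let $f(x,y)=x*y$. Take an orthonormal basis $(e_i)$,
with matrix units $E_{ij}$, and let $l_i$ and $r_i$ be the left and right
multiplications by $e_i$. Then $l_i^t=r_i$ and
$G_f=\sum_{i,j}E_{ij}\otimes r_il_j$, so that
\[
L_f(E_{ij}-E_{ji})=\tfrac14\,r_il_j\qquad(i\neq j).
\]
Therefore $2L_f$ is the order $3$ automorphism of $\so(\cS)$ given by the
principle of local triality (see \cite[\S 45]{KMRT}).
\end{example}

For $b\in\End(X)$ and an orthonormal basis $(e_i)$ of $X$, write
\[
\widehat b=(\dim X)^{-1/2}\sum_i be_i\otimes e_i\in X\otimes X.
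\]
Then
\begin{equation}\label{eq:hat}
\la\widehat a,\widehat b\ra=\la a,b\ra,\qquad
(a\otimes a')\widehat b=\widehat{aba'^t}.
\end{equation}

The next lemma is a form of the familiar fact that completely positive maps are
closed under adjoints and composition (see \cite{Cho75}).

\begin{lemma}\label{le:closure}
If $L:\so(X)\rightarrow\so(Y)$ and $M:\so(Y)\rightarrow\so(Z)$ are admissible, so
are $L^*$ and $ML$.
\end{lemma}
\begin{proof}
The flip $X\otimes Y\rightarrow Y\otimes X$ carries $[L]$ to $[L^*]$. Now let
$J(x\otimes z)=x\otimes\widehat\id\otimes z\in X\otimes Y\otimes Y\otimes Z$. By
\eqref{eq:hat}, $J^*(a\otimes b\otimes b'\otimes a')J=\la b,b'\ra\,a\otimes a'$.
Hence
\[
J^*\bigl((\id+[L])\otimes(\id+[M])\bigr)J=\id+[ML],
\]
and the left hand side is positive semidefinite.
\end{proof}

\section{Squares and Casimir operators}\label{se:squares}

The trilinear form $\tau(aa'a'')$ is alternating on $\so(X)$, since it is
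invariant under cyclic permutations and transposition gives
$\tau(aa'a'')=-\tau(a''a'a)$.

\begin{df}
Let $L:\so(X)\rightarrow\so(Y)$ be a linear map, with singular value
decomposition \eqref{eq:svd}.
\begin{itemize}
\item The \emph{square} of $L$ is the map $L\star L:\so(X)\rightarrow\so(Y)$
given by
\[
\la(L\star L)(a),b\ra
=\sum_{\alpha,\alpha'}\tau(a\alpha\alpha')\,\tau\bigl(bL(\alpha)L(\alpha')\bigr)
=\sum_{i,j}c_ic_j\,\tau(a\alpha_i\alpha_j)\,\tau(b\beta_i\beta_j).
\]
\item The map $\kappa_L:\so(X)\rightarrow\so(X)$ is given by
$\kappa_L(a)=\sum_jc_j^2\,\alpha_j^ta\alpha_j$.
\item The \emph{Casimir operator} of $L$ is
$C_L=\sum_jc_j^2\,\alpha_j^t\alpha_j\in\End(X)$, and we put
$\gamma(L)=\max\{\|C_L\|,\|C_{L^*}\|\}$.
\end{itemize}
\end{df}

Both $\kappa_L$ and $C_L$ depend only on $L^*L$. The map $\kappa_L$ is
self-adjoint, $C_L$ is positive semidefinite, and
\begin{equation}\label{eq:Casimir}
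\|L\|_2^2=\tau(C_L)\leq\gamma(L).
\end{equation}
Also, for any $M:\so(X)\rightarrow\so(Y)$, the definitions give
\begin{equation}\label{eq:triple}
\tau([L]^2[M])=\tr\bigl(M^*(L\star L)\bigr).
\end{equation}

\begin{lemma}\label{le:estimates}
For any linear map $L:\so(X)\rightarrow\so(Y)$:
\begin{enumerate}
\item $\|\kappa_L\|\leq\gamma(L)$ and $\|L\star L\|\leq\gamma(L)$.
\item $\|L\star L\|_2^2\leq\tau([L]^4)$.
\item If $X=Y$ and $L$ is positive semidefinite, then so is $L\star L$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\alpha_j^t\alpha_j=\alpha_j\alpha_j^t$, both $\sum_jc_j^2|a\alpha_j|^2$ and
$\sum_jc_j^2|\alpha_ja|^2$ are at most $\|C_L\|\,|a|^2$. Since
$\la\kappa_L(a),b\ra=\sum_jc_j^2\la a\alpha_j,\alpha_jb\ra$, the first bound
follows from the Cauchy--Schwarz inequality. For the second one, the inequalities
of Cauchy--Schwarz and Bessel give
\[
\begin{split}
\la(L\star L)(a),b\ra^2
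&\leq\Bigl(\sum_{i,j}c_i^2\,\tau(a\alpha_i\alpha_j)^2\Bigr)
     \Bigl(\sum_{i,j}c_j^2\,\tau(\beta_jb\beta_i)^2\Bigr)\\
&\leq\Bigl(\sum_ic_i^2|a\alpha_i|^2\Bigr)\Bigl(\sum_jc_j^2|\beta_jb|^2\Bigr)
 \leq\gamma(L)^2|a|^2|b|^2.
\end{split}
\]

By \eqref{eq:traces} and \eqref{eq:triple}, $[L\star L]$ is the orthogonal
projection of $[L]^2$ onto $\so(X)\otimes\so(Y)$, and this proves (2). In (3) we
may take $\beta_j=\alpha_j$, and then the assertion is clear from the definition.
\end{proof}

\section{Fourth moments}\label{se:moments}

The next result compares the eigenvalues of $[L]$ with the singular values of
$L$. Its proof is a fourth power version of Haagerup's Cauchy--Schwarz inequality
for tensor products (see \cite[Chapter 7]{Pis03}).

\begin{proposition}\label{pr:fourth}
Let $L:\so(X)\rightarrow\so(Y)$ be admissible, with $\dim X=r$ and $\dim Y=s$.
Then
\[
\tau\bigl((\id-[L])^4\bigr)\leq rs\,\bigl(1+\|L\|_4^4\bigr).
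\]
\end{proposition}
\begin{proof}
Fix orthonormal bases of $X$ and $Y$. Since $G=\id+[L]$ is positive semidefinite,
there are $r\times s$ matrices $M_k$ such that
\begin{equation}\label{eq:entries}
G_{(i,j),(i',j')}=\sum_kM_k(i,j)M_k(i',j')
=\delta_{ii'}\delta_{jj'}+\sum_lc_l\,\alpha_l(i,i')\beta_l(j,j').
\end{equation}
Interchanging $j$ and $j'$ changes the sign of the last sum. Thus the entries of
$G'=\id-[L]$ are $G'_{(i,j),(i',j')}=\sum_kM_k(i,j')M_k(i',j)$, and
\[
\tr(G'^4)=\sum\ \prod_{h\in\ZZ/4\ZZ}M_{k_h}(i_h,j_{h+1})\,M_{k_h}(i_{h+1},j_h),
\]
the sum being over all the indices $i_h$, $j_h$, $k_h$. Four of the eight factors
involve only $i_1,j_2,i_3,j_4$, and the other four only $j_1,i_2,j_3,i_4$.
Summing over these indices, we get
\[
\tr(G'^4)=\sum_{k_1,\ldots,k_4}
\tr(M_{k_1}M_{k_2}^tM_{k_3}M_{k_4}^t)\,\tr(M_{k_2}M_{k_3}^tM_{k_4}M_{k_1}^t).
\]
By the Cauchy--Schwarz inequality, this is at most
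\[
\sum_{k_1,\ldots,k_4}\tr(M_{k_1}M_{k_2}^tM_{k_3}M_{k_4}^t)^2
=\tr\bigl((\Phi\Phi^t)^2\bigr),\qquad\text{where }\Phi=\sum_kM_k\otimes M_k.
\]
The entry of $\Phi$ in row $(i,i')$ and column $(j,j')$ is \eqref{eq:entries}.
The matrices $\id/\sqrt r$ and $\alpha_l/\sqrt r$ are orthonormal for the
standard scalar product of $\RR^{r\times r}$, and similarly for $Y$. So the
nonzero singular values of $\Phi$ are $\sqrt{rs}$ and the numbers $c_l\sqrt{rs}$.
Hence $\tr(G'^4)\leq r^2s^2(1+\|L\|_4^4)$.
\end{proof}

\begin{corollary}\label{co:fourth}
Under the same conditions,
\[
\|L\|_2^6\leq 4\,\tau([L]^4)\leq 64\,rs\,\bigl(1+\|L\|_4^4\bigr).
\]
\end{corollary}
\begin{proof}
Let $\omega$ be an eigenvalue of $[L]$, chosen uniformly at random, counting
multiplicities. Then $\omega\geq-1$, and $\omega$ has mean $0$, so the mean of
$|\omega|$ is at most $2$. The mean of $\omega^2$ is $\|L\|_2^2$, and H\"older's
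inequality gives the first bound. The second one follows from Proposition
\ref{pr:fourth}, because $\omega^4\leq 8\bigl((1-\omega)^4+1\bigr)$.
\end{proof}

\begin{remark}
Proposition \ref{pr:fourth} is an equality in Example \ref{ex:symmetric}. There
$L$ has $28$ singular values equal to $\frac12$, and $G_f$ has eigenvalues $8$
and $0$, with multiplicities $8$ and $56$. Both sides equal $176$.
\end{remark}

\section{Three copies of a composition}\label{se:three}

This section does not involve the dimensions of the spaces.

\begin{theorem}\label{th:three}
Consider admissible maps
\[
L_1:\so(X')\rightarrow\so(Y),\quad L_2:\so(X)\rightarrow\so(Y),\quad
L_3:\so(X)\rightarrow\so(Y'),
\]
and arbitrary linear maps $U:\so(X)\rightarrow\so(X')$ and
$V:\so(Y)\rightarrow\so(Y')$. Put $H=L_1U$ and $H'=V^*L_3$. Then
\[
\Bigl(\tau\bigl([H][L_2][H']\bigr)-\tr(H^*H')\Bigr)^2
\leq\|U\|_2^2\,\|V\|_2^2+T_{12}+T_{13}+T_{23},
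\]
where
\[
\begin{split}
T_{12}&=\tr\bigl(L_2^*\,\kappa_V\,L_1\,(U\star U)\bigr),\\
T_{13}&=\tr\bigl(L_3^*\,(V\star V)\,L_1\,(U\star U)\bigr),\\
T_{23}&=\tr\bigl(L_3^*\,(V\star V)\,L_2\,\kappa_U\bigr).
\end{split}
\]
\end{theorem}
\begin{proof}
After reordering the factors, $K=(\id+[L_1])\otimes(\id+[L_2])\otimes(\id+[L_3])$
is a positive semidefinite operator on
$(X'\otimes X\otimes X)\otimes(Y\otimes Y\otimes Y')$. It expands as
\begin{equation}\label{eq:K}
K=\sum(a_1\otimes a_2\otimes a_3)\otimes(b_1\otimes b_2\otimes b_3),
\end{equation}
where each pair $(a_i,b_i)$ is either $(\id,\id)$ or $(\alpha,L_i(\alpha))$, with
$\alpha$ in an orthonormal basis. In the latter case we say that the index $i$ is
\emph{skew}.

Let $p$ and $q$ be chosen independently and uniformly in orthonormal bases of
$X'$ and $Y'$, and let $\mathbb{E}$ denote the mean. Note that
$\mathbb{E}\la ap,a'p\ra=\la a,a'\ra$, and similarly for $q$. Define
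\[
\begin{aligned}
x&=\sum_\alpha U(\alpha)p\otimes\widehat\alpha,&\qquad
x_0&=p\otimes\widehat\id,\\
y&=\sum_\beta\widehat\beta\otimes V(\beta)q,&
y_0&=\widehat\id\otimes q,
\end{aligned}
\]
and put $u=x\otimes y$, $v=x_0\otimes y_0$. As $K$ is positive semidefinite,
\begin{equation}\label{eq:CS}
\bigl(\mathbb{E}\la Kv,u\ra\bigr)^2\leq
\mathbb{E}\la Kv,v\ra\ \mathbb{E}\la Ku,u\ra.
\end{equation}
The three means will be computed using \eqref{eq:hat} and \eqref{eq:K}.

\smallskip
\noindent\textbf{(i)}\quad $\mathbb{E}\la Kv,v\ra=1$.

A term of \eqref{eq:K} contributes
$\tau(a_1)\,\tau(a_2a_3^t)\,\tau(b_1b_2^t)\,\tau(b_3)$. This is zero if $1$ or
$3$ is skew. If neither is, it is still zero when $2$ is skew. Only the identity
term remains.

\smallskip
\noindent\textbf{(ii)}\quad
$\mathbb{E}\la Kv,u\ra=\tau([H][L_2][H'])-\tr(H^*H')$.

A term of \eqref{eq:K} contributes
\[
\Bigl(\sum_\alpha\la a_1,U(\alpha)\ra\la a_2a_3^t,\alpha\ra\Bigr)
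\Bigl(\sum_\beta\la b_1b_2^t,\beta\ra\la b_3,V(\beta)\ra\Bigr).
\]
This is zero unless both $1$ and $3$ are skew, in which case it equals
\[
\la a_2a_3^t,U^*(a_1)\ra\,\la b_1b_2^t,V^*(b_3)\ra.
\]
The terms in which $2$ is not skew add up to
\[
-\sum_{a_1,a_3}\la a_3,U^*(a_1)\ra\la L_1(a_1),H'(a_3)\ra=-\tr(H^*H').
\]
Those in which $2$ is skew add up to
\[
\sum_{a_1,a_2,a_3}\tau\bigl(U^*(a_1)\,a_2\,a_3\bigr)\,
\tau\bigl(L_1(a_1)L_2(a_2)H'(a_3)\bigr)=\tau([H][L_2][H']),
\]
because $\sum_{a_1}U^*(a_1)\otimes L_1(a_1)=[H]$.

\smallskip
\noindent\textbf{(iii)}\quad
$\mathbb{E}\la Ku,u\ra=\|U\|_2^2\|V\|_2^2+T_{12}+T_{13}+T_{23}$.

A term of \eqref{eq:K} contributes $\xi(a_1,a_2,a_3)\,\eta(b_1,b_2,b_3)$, where
\[
\begin{split}
\xi(a_1,a_2,a_3)&=\mathbb{E}\la(a_1\otimes a_2\otimes a_3)x,x\ra
=\sum_{\alpha,\alpha'}\la a_1U(\alpha),U(\alpha')\ra\la a_2\alpha a_3^t,\alpha'\ra,\\
\eta(b_1,b_2,b_3)&=\mathbb{E}\la(b_1\otimes b_2\otimes b_3)y,y\ra
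=\sum_{\beta,\beta'}\la b_1\beta b_2^t,\beta'\ra\la b_3V(\beta),V(\beta')\ra.
\end{split}
\]
If one or three indices are skew, then $a_1\otimes a_2\otimes a_3$ is a
skew-symmetric operator, so $\xi(a_1,a_2,a_3)=0$. The term with no skew index
gives $\|U\|_2^2\|V\|_2^2$.

For skew-symmetric $a$ and $a'$ we have
\[
\la aU(\alpha),U(\alpha')\ra=-\tau\bigl(aU(\alpha)U(\alpha')\bigr),\qquad
\la a'\alpha,\alpha'\ra=\la\alpha a'^t,\alpha'\ra=-\tau(a'\alpha\alpha').
\]
Hence
\[
\xi(a,a',\id)=\xi(a,\id,a')=\la a,(U\star U)(a')\ra.
\]
Using a basis of eigenvectors of $U^*U$, we also get
$\xi(\id,a,a')=\la a,\kappa_U(a')\ra$. In the same way,
\[
\eta(b,\id,b')=\eta(\id,b,b')=\la(V\star V)(b),b'\ra,\qquad
\eta(b,b',\id)=\la\kappa_V(b),b'\ra.
\]
So the terms whose skew indices are $1$ and $2$ add up to
\[
\sum_{a_1,a_2}\la a_1,(U\star U)(a_2)\ra\,\la\kappa_VL_1(a_1),L_2(a_2)\ra=T_{12},
\]
and the pairs $\{1,3\}$ and $\{2,3\}$ give $T_{13}$ and $T_{23}$ in the same
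manner.

\smallskip
The theorem follows by substituting (i), (ii) and (iii) into \eqref{eq:CS}.
\end{proof}

\begin{remark}
The essential point is the vanishing, in step (iii), of the terms with three skew
indices. The corresponding terms in step (ii) survive, and they are the dominant
ones there.

The inequality is sharp. For the multiplication of the quaternions, $L=L_f$ has
three singular values equal to $1$. With $L_i=L$, $U=L^*L$ and $V=LL^*$, the
theorem reads $(6-3)^2\leq 9-6+12-6$.
\end{remark}

Theorem \ref{th:three} will be applied twice, to bound the quantity
\[
\Delta(L)=\max\bigl\{\tau([L^*L]^3),\,\tau([LL^*]^3)\bigr\}
\]
from below and from above.

\begin{corollary}\label{co:lower}
Let $L$ be admissible, with $m=\|L\|_4^4\geq 16$. Then
\[
m^4\leq 24\,\max\{\gamma(L^*L),\gamma(LL^*)\}\,\Delta(L).
\]
\end{corollary}
\begin{proof}
Take $L_1=L_2=L_3=L$, $U=L^*L$ and $V=LL^*$, so that $H=H'=LL^*L$, and let
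$G=\id+[L]$. The form $(A,B)\mapsto\tau(A^tGB)$ is positive semidefinite,
$\tau(G)=1$, and $\tau(G[H])=\tr(L^*H)=m$. The Cauchy--Schwarz inequality for
$A=\id$ and $B=[H]$ gives $\tau([H]G[H])\geq m^2$. Since
$\|H\|_2^2=\sum_jc_j^6\leq m^{3/2}$,
\[
\tau([H][L][H])-\tr(H^*H)=\tau([H]G[H])-2\|H\|_2^2\geq m^2-2m^{3/2}
\geq\tfrac12m^2.
\]

By Lemma \ref{le:estimates}.(3), the maps $L(U\star U)L^*$ and $L^*(V\star V)L$
are positive semidefinite. By \eqref{eq:triple}, their traces are $\tau([U]^3)$
and $\tau([V]^3)$. Therefore, Lemma \ref{le:estimates}.(1) gives
\[
T_{12}\leq\gamma(V)\,\tau([U]^3),\qquad T_{13},\,T_{23}\leq\gamma(U)\,\tau([V]^3).
\]
Finally, $\|U\|_2^2\|V\|_2^2=m^2\leq\frac18m^4$. Theorem \ref{th:three} now gives
\[
\tfrac14m^4\leq\tfrac18m^4+3\max\{\gamma(U),\gamma(V)\}\,\Delta(L).\qedhere
\]
\end{proof}

\begin{corollary}\label{co:upper}
Let $L$ be admissible, and put $P=\bigl(\gamma(L)^2\,\tau([L]^4)\bigr)^{1/4}$.
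Then
\[
\bigl(\Delta(L)-\|L\|_4^4\bigr)^2\leq
\|L\|_2^4+\|L\|_4^2\,P^2+2\gamma(L)\,\|L\|_4^3\,P.
\]
\end{corollary}
\begin{proof}
The statement does not change if $L$ is replaced by $L^*$, so we may assume that
$\Delta(L)=\tau([L^*L]^3)$. Take $L_1=L^*$, $L_2=L^*L$ and $L_3=L$, which are
admissible by Lemma \ref{le:closure}, and take $U=V=L$. Then $H=H'=L^*L$, and the
left hand side in Theorem \ref{th:three} is $(\Delta(L)-\|L\|_4^4)^2$.

By Lemma \ref{le:estimates},
$\|L\star L\|_4^4\leq\|L\star L\|^2\,\|L\star L\|_2^2\leq P^4$. Now
\[
\begin{split}
T_{12}&=\tr\bigl(L^*L\,\kappa_L\,L^*(L\star L)\bigr),\\
T_{13}&=\tr\bigl(L^*(L\star L)L^*(L\star L)\bigr),\\
T_{23}&=\tr\bigl(L^*(L\star L)L^*L\,\kappa_L\bigr).
\end{split}
\]
Apply H\"older's inequality, with the operator norm for $\kappa_L$ and the norm
$\|\cdot\|_4$ for the other four factors. It gives
$|T_{13}|\leq\|L\|_4^2P^2$ and $|T_{12}|,|T_{23}|\leq\gamma(L)\|L\|_4^3P$.
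\end{proof}

\section{Balanced admissible maps}\label{se:balanced}

The two corollaries above are useful when the Casimir operators have no
eigenvalue much larger than the average. The triality map need not have this
property, but it can be replaced by an admissible map that does. The variational
argument is in the spirit of operator scaling \cite{Gur04}.

\begin{proposition}\label{pr:balanced}
Let $f:X\times Y\rightarrow Z$ be a composition of size $[r,s,N]$. Put
\begin{equation}\label{eq:lambda_mu}
\lambda=\frac{rs}{32N},\qquad\mu=\frac{\lambda^3}{rs},
\end{equation}
and assume that $\mu\geq 2^{23}$. Then there is an admissible map
$L:\so(X)\rightarrow\so(Y)$ such that
\[
\gamma(L)\leq\lambda,\qquad\gamma(L^*L)\leq\mu,\qquad\gamma(LL^*)\leq\mu,\qquad
2^{-19}\mu\leq\|L\|_4^4\leq\mu.
\]
\end{proposition}
\begin{proof}
For invertible $a\in\End(X)$ and $b\in\End(Y)$ with $\|a\|,\|b\|\leq 1$, define
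$L_{a,b}$ by $[L_{a,b}]=(a\otimes b)^t[L_f](a\otimes b)$. This map is admissible,
because
\[
\id+[L_{a,b}]=(a\otimes b)^tG_f(a\otimes b)+(\id-a^ta\otimes b^tb).
\]
Consider the function
\[
F(a,b)=\frac{\|L_{a,b}\|_2^2}{\lambda}+\frac{\|L_{a,b}\|_4^4}{\mu}
-\frac{\log|\det a|}{r}-\frac{\log|\det b|}{s}.
\]
Its four terms are nonnegative, and it tends to infinity if $\det a$ or $\det b$
tends to $0$. So it attains its minimum at some $(a,b)$. It does not change if
$a$ and $b$ are multiplied on the right by orthogonal operators, so we may assume
that $a$ and $b$ are symmetric and positive definite. Let $L=L_{a,b}$, with
singular value decomposition \eqref{eq:svd}. We proceed in three steps.

\smallskip
\noindent\textbf{(i)}\quad The upper bounds.

Let $S\in\End(X)$ be symmetric. If $a$ is replaced by $ae^{\epsilon S}$, then $L$
is replaced by $LR_\epsilon$, where
$R_\epsilon(\alpha)=e^{\epsilon S}\alpha e^{\epsilon S}$ is self-adjoint on
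$\so(X)$. For $k=1,2$, the derivative of
$\tr\bigl((R_\epsilon L^*LR_\epsilon)^k\bigr)$ at $\epsilon=0$ is
\[
2k\sum_jc_j^{2k}\la\alpha_j,S\alpha_j+\alpha_jS\ra
=4k\sum_jc_j^{2k}\,\tau(S\alpha_j^t\alpha_j).
\]
Hence
\begin{equation}\label{eq:derivative}
\frac{d}{d\epsilon}\Big|_{\epsilon=0}F(ae^{\epsilon S},b)
=\tau\bigl(S(B-\id)\bigr),\qquad\text{where }
B=\frac4\lambda\,C_L+\frac8\mu\,C_{L^*L}.
\end{equation}
If $S$ is negative semidefinite, then $\|ae^{\epsilon S}\|\leq 1$ for
$\epsilon\geq 0$, so this derivative is nonnegative. It follows that $B\leq\id$,
and hence $\|C_L\|\leq\lambda$ and $\|C_{L^*L}\|\leq\mu$. Varying $b$, we get
$\|C_{L^*}\|\leq\lambda$ and $\|C_{LL^*}\|\leq\mu$. Also,
$\|L\|_4^4=\tau(C_{L^*L})\leq\mu$.

\smallskip
\noindent\textbf{(ii)}\quad The number
$\tau(B)=4\|L\|_2^2/\lambda+8\|L\|_4^4/\mu$ is at least $\frac12$.

Assume the contrary. Let $X_1=\ker(a-\id)$, and let $S$ be the orthogonal
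projection onto $X_1^\perp$. The eigenvalues of $a$ on $X_1^\perp$ are less than
$1$, so $\|ae^{\epsilon S}\|\leq 1$ for small $\epsilon\geq 0$. By
\eqref{eq:derivative},
\[
\tau(S)\leq\tau(SB)\leq\tau(B)<\tfrac12.
\]
Thus $\dim X_1>r/2$. In the same way, $Y_1=\ker(b-\id)$ has dimension greater
than $s/2$.

Let $G_1$ be the compression of $\id+[L]$ to $X_1\otimes Y_1$, and let $d$ be the
dimension of this space, so that $rs/4\leq d\leq rs$. As $a$ and $b$ fix $X_1$
and $Y_1$ elementwise, $G_1$ is also the compression of $G_f$. So it has rank at
most $N$ and trace $d$, and hence $\tr(G_1^2)\geq d^2/N$. Therefore,
\[
rs\,\|L\|_2^2=\tr([L]^2)\geq\tr\bigl((G_1-\id)^2\bigr)\geq\frac{d^2}{N}-d
\geq rs\,(2\lambda-1).
\]
Since $\mu\geq1$, we have $\lambda\geq 1$. Thus $\|L\|_2^2\geq\lambda$, and this
contradicts $\tau(B)<\frac12$.

\smallskip
\noindent\textbf{(iii)}\quad The lower bound.

By (ii), either $\|L\|_4^4\geq\mu/32$, and we are done, or
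$\|L\|_2^2\geq\lambda/16$. In the second case, Corollary \ref{co:fourth} gives
\[
1+\|L\|_4^4\geq\frac{\lambda^3}{16^3\cdot 64\,rs}=2^{-18}\mu,
\]
and $2^{-18}\mu-1\geq 2^{-19}\mu$.
\end{proof}

\section{Hurwitz's problem and growth of composition algebras}\label{se:Hurwitz}

The main result can now be proved.

\begin{theorem}\label{th:main}
There is an absolute constant $c>0$ such that any composition of size $[r,s,N]$
satisfies
\[
N\geq c\,(rs)^{17/28}.
\]
In particular, $N_\ZZ(n)\geq N_\RR(n)\geq c\,n^{17/14}$ for all $n$.
\end{theorem}
\begin{proof}
With $\lambda$ and $\mu$ as in \eqref{eq:lambda_mu}, we must show that
$\lambda\ll(rs)^{11/28}$. If $\mu<2^{23}$, then $\lambda\ll(rs)^{1/3}$, which is
stronger. So assume that $\mu\geq 2^{23}$, and take $L$ as in Proposition
\ref{pr:balanced}. Since $N\geq\sqrt{rs}$, we have $\lambda^2\leq rs$, and hence
$1\leq\mu\leq\lambda$.

As $\|L\|_4^4\geq 2^{-19}\mu\geq 16$, Corollary \ref{co:lower} applies. It gives
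$\mu^4\ll\mu\,\Delta(L)$, that is,
\begin{equation}\label{eq:Delta_lower}
\mu^3\ll\Delta(L).
\end{equation}

On the other hand, $\|L\|_2^2\leq\lambda$ by \eqref{eq:Casimir}, and
$\tau([L]^4)\ll rs\mu=\lambda^3$ by Corollary \ref{co:fourth}. So
$P\ll\lambda^{5/4}$ in Corollary \ref{co:upper}, and we obtain
\[
\bigl(\Delta(L)-\|L\|_4^4\bigr)^2\ll
\lambda^2+\mu^{1/2}\lambda^{5/2}+\mu^{3/4}\lambda^{9/4}\ll\mu^{1/2}\lambda^{5/2}.
\]
Since $\|L\|_4^4\leq\mu\leq\mu^{1/4}\lambda^{5/4}$, this implies
\begin{equation}\label{eq:Delta_upper}
\Delta(L)\ll\mu^{1/4}\lambda^{5/4}.
\end{equation}

From \eqref{eq:Delta_lower} and \eqref{eq:Delta_upper} we get
$\mu^{11}\ll\lambda^5$. Substituting $\mu=\lambda^3/(rs)$ gives
$\lambda^{28}\ll(rs)^{11}$, as required.
\end{proof}

\begin{remark}
Equation \eqref{eq:triple} and Lemma \ref{le:estimates} give at once
$\Delta(L)\leq\mu\lambda$. With this in place of \eqref{eq:Delta_upper}, the
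proof yields $N_\RR(n)\gg n^{6/5}$, which is the exponent obtained for integer
coefficients in \cite{HWY13}. The second application of Theorem \ref{th:three}
accounts for the gain over that exponent. There is no reason to expect $17/14$ to
be optimal. The constant $c$ given by the proof is very small, so the theorem
adds nothing to the known tables for small $r$ and $s$.
\end{remark}

\begin{corollary}\label{co:ordered}
Let $\FF$ be an ordered field, let $q_X$, $q_Y$, $q_Z$ be positive definite
quadratic forms over $\FF$ of dimensions $r,s,N\geq 1$, and let $f$ be a bilinear
map with $q_Z\bigl(f(x,y)\bigr)=q_X(x)q_Y(y)$. Then $N\geq c(rs)^{17/28}$.
\end{corollary}
\begin{proof}
Over the real closure of $\FF$ the three forms become sums of squares, so there
is an identity \eqref{eq:Hurwitz} over a real closed field. Its existence amounts
to the solvability of a system of polynomial equations with integer coefficients.
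By Tarski's transfer principle, there is then such an identity over $\RR$.
\end{proof}

Composition algebras without a unity may have infinite dimension (see
\cite{UW60,EP97}). For instance, the free nonassociative algebra over an ordered
field has a positive definite multiplicative norm, for which the monomials are
orthonormal. The last result is a quantitative form of Hurwitz's theorem for such
algebras.

\begin{corollary}\label{co:growth}
Let $(\cA,*)$ be an algebra of arbitrary dimension over an ordered field, endowed
with a positive definite quadratic form $q$ such that $q(x*y)=q(x)q(y)$ for all
$x,y\in\cA$.
\begin{enumerate}
\item For any finite dimensional subspace $W$, the span $W*W$ of the products of
two elements of $W$ has dimension at least $c\,(\dim W)^{17/14}$.
\item Assume that $\cA$ is finitely generated and infinite dimensional. Let
$g(d)$ be the dimension of the span of the products of at most $d$ generators,
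and let $\rho=\log_2(17/14)>0.28$. Then there is an $\varepsilon>0$ such that
$g(d)\geq\exp(\varepsilon d^\rho)$ for all large $d$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $W\neq0$, the first part is Corollary \ref{co:ordered} applied to the product
$W\times W\rightarrow W*W$. It implies that $g(2d)\geq c\,g(d)^{17/14}$. We may
assume that $c\leq 1$. Then $h=c^{14/3}g$ satisfies $h\leq g$ and
$h(2d)\geq h(d)^{17/14}$. The function $h$ is nondecreasing and unbounded, so
there is a $d_0$ with $\log h(d_0)\geq 1$. For $2^kd_0\leq d<2^{k+1}d_0$ we
conclude that
\[
\log g(d)\geq\log h(2^kd_0)\geq(17/14)^k\geq(d/2d_0)^\rho.\qedhere
\]
\end{proof}

\end{document}
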